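# Tight Work–Span Trade-offs for Monotone Dynamic Programming and Reachability

Claude

*Autonomous unpublished manuscript*

## Abstract

The classic dynamic programming (DP) recurrences with non-local dependencies can be solved with optimal work, or in polylogarithmic span. For real weights, no known algorithm does both. We show that no *monotone* algorithm can, and we determine the best work at every span $D$ up to polylogarithmic factors. It is $n^2+n^3/D^2$ for the LWS recurrence, $n^4+n^6/D^4$ for RNA, and $n^3+n^5/D^3+n^6/D^7$ for GAP and Parenthesis.

The lower bounds are unconditional. They hold for randomized circuits whose gates are arbitrary nondecreasing real functions, and for every approximation ratio. The matching algorithms include deterministic ones for GAP and Parenthesis with $O(n^3)$ work and $O(n^{2/3}\log n)$ span, where the previous exponent for real weights was $3/4$.

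The same method proves the transitive closure bottleneck in the monotone model. For reachability in DAGs with $N$ edges, the trade-off is $N^2/D+N^3/D^5$ up to a factor $N^{\varepsilon}$. Thus almost linear work forces almost linear span, and polylogarithmic span forces almost cubic work.

## 1 Introduction

The *work* of a parallel algorithm is its total number of operations, and its *span* is its longest chain of dependent operations. Ideally, the work matches the sequential algorithm and the span is polylogarithmic. This goal has been out of reach for DP recurrences in which a table entry depends on many others. The standard examples are the least-weight subsequence (LWS), GAP, RNA and Parenthesis recurrences.

Blelloch and Gu [BG18] gave cache-oblivious algorithms for all four, with optimal work and optimal or nearly optimal cache complexity. Their span is $O(n)$ for LWS and $O(n^{\log_2 3})$ for the other three. Polylogarithmic span is also possible, at a high price: about $n^3$ work instead of $n^2$ for LWS, and about $n^6$ instead of $n^3$ for Parenthesis [Ryt88].

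Between these extremes, Galil and Park [GP94] obtained optimal work with span $\tilde O(\sqrt n)$ for LWS and RNA, and $\tilde O(n^{3/4})$ for Parenthesis. Tang [Tan19] reached $\tilde O(n^{3/4})$ for GAP. Is the extra work necessary? How low can the span go before it appears?

Each of these algorithms applies a fixed pattern of minimum and addition operations to its input. We answer both questions for all such algorithms, and more generally for algorithms that apply a fixed or random pattern of nondecreasing operations. We call them *monotone*. Table 1 gives the answer.

| Problem | Work at span $D$ | Least span with sequential work | Work at polylogarithmic span |
|---|---|---|---|
| LWS | $n^2+n^3/D^2$ | $n^{1/2}$ | $n^3$ |
| GAP, Parenthesis | $n^3+n^5/D^3+n^6/D^7$ | $n^{2/3}$ | $n^6$ |
| RNA | $n^4+n^6/D^4$ | $n^{1/2}$ | $n^6$ |
| Reachability in DAGs with $N$ edges | $N^2/D+N^3/D^5$ | $N$ | $N^3$ |

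*Table 1: Trade-offs for monotone algorithms. The first three rows are tight up to polylogarithmic factors. The last is tight up to $N^\varepsilon$ for every fixed $\varepsilon>0$.*

Our first contribution is a lower bound for one abstract problem, finding a cheap *ladder* (Section 3), which all these problems contain. We show that every gate of a monotone circuit can be given a small fixed set of table indices. On a random ladder, the gate is responsible for a piece whose boundary lies in this set. A sequential algorithm can grow a single prefix, which has one boundary. A shallow circuit must build pieces in the middle and join them, and a join involves three boundaries. Few ladders fit any one such gate, so many gates are needed (Section 4).

Our second contribution is an algorithm that meets all these bounds (Section 5). Its ingredients are standard, but it improves the known trade-offs for GAP and Parenthesis.

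The main consequences are the following.

- **The classic bounds for LWS and RNA are optimal among monotone algorithms.** So is the $n^6$ work of Rytter's algorithm for Parenthesis at polylogarithmic span (Theorems 10, 12 and 13).
- **For GAP and Parenthesis the right exponent is $2/3$.** We give deterministic algorithms with $O(n^3)$ work and $O(n^{2/3}\log n)$ span. Any polynomially smaller span costs polynomially more work (Theorems 11 and 13).
- **The transitive closure bottleneck holds for monotone circuits.** The term refers to the apparent need to compute all-pairs information in order to solve a single-source problem in low span [KR90]. We prove that the corresponding cubic work is necessary, even for one pair of vertices in a sparse DAG (Theorem 14).

## 2 Preliminaries and Related Work

**Monotone circuits.** A *monotone circuit* is a DAG with one output node. An *input* node holds a weight or a constant. A *gate* $g=g_1\circ g_2$ applies to its two children any binary operation on $\mathbb R\cup\{\infty\}$ that is nondecreasing in both arguments. Examples are minimum, maximum, addition and soft minimum. We write $W$ for the number of nodes. The *depth* of a node is the length of the longest path to it from an input.

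A monotone algorithm with work $W$ and span $D$ unrolls into a circuit with $O(W)$ nodes and depth $O(D)$. Our algorithms consist of parallel loops and reductions, and are race-free in the nested-parallel model used in [BG18].

**Problem definitions.** Our lower bounds concern the *zero test*. All weights are 0 or 1, and the circuit must *accept* (output a value at most 0) exactly when the optimum is 0. A circuit that approximates the optimum within any factor solves the zero test. So does a monotone Boolean circuit for the decision problem, after we read 0 as "true", OR as minimum and AND as maximum.

A *randomized* circuit is a distribution over circuits of size at most $W$ and depth at most $D$. It must be correct with probability at least $2/3$ on every input.

The notations $\tilde O$ and $\tilde\Omega$ hide polylogarithmic factors. A recurrence has **trade-off** $f(n,D)$ if both of the following hold for every integer $1\le D\le n$.

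1. Every randomized monotone circuit of depth $D$ for its zero test has $\tilde\Omega(f(n,D))$ nodes.
2. A $(\min,+)$ algorithm solves it for arbitrary real weights with $\tilde O(f(n,D))$ work and $\tilde O(D)$ span, either deterministically or with high probability.

**Monotone lower bounds.** Jukna [Juk14] discusses $(\min,+)$ circuits as a model of DP. Karchmer and Wigderson [KW90] proved that monotone circuits for connectivity have depth $\Omega(\log^2 n)$. We know of no earlier superlinear size bound for reachability in DAGs at larger depths. The closest results are of three kinds.

- Strong monotone size–depth trade-offs are known for specially constructed functions [GMRS24, RFJNP24]. Those of [RFJNP24] lose additive constants in the exponent of the size, and for our problems these constants are the whole question.
- For monotone *arithmetic* circuits, the complexity of a fixed pattern graph is governed by its tree decompositions [KPR20], also at constant depth [BCCD25]. Our ladders are patterns whose length grows with $n$, and our circuits are more general.
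- Bernstein et al. [BFH+26] give multi-output OR functions for which monotone circuits of almost optimal size need depth about $n^{1/56}$. There the graph is fixed and the input is a set of sources. In our problem the input is the set of edges, and the results are incomparable.

**Origins of the techniques.** Lemma 2 is a form of Razborov's approximation method [Raz85, AB87], which was extended to real gates in [Pud97, HC99]. Using sunflowers to turn a circuit into a simpler combinatorial object follows the lifting literature [GGKS20, LMM+22, RV25]. Our no-instances use the parity construction of [Tse68, CFI92]. Parity constraints on long thin grids also underlie [RFJNP24].

Our algorithm combines the blocking of [GP94] with the vertex sampling of [UY91], used at several scales as in [KS21]. Viewing the Parenthesis table as a shortest path problem goes back to [GP94, Bra94].

**Scope of the lower bounds.** They do not apply to algorithms that subtract or branch on the data, and such algorithms can do better on restricted inputs. Reachability can be solved with near-linear work and $n^{1/2+o(1)}$ span [JLS19]; see also [ABPS26, KP26]. For polynomially bounded nonnegative integer weights, the shortest path algorithm of [HLMT26], which uses fast matrix multiplication, goes below the spans in the third column of Table 1. Our results show that these improvements have to leave the monotone model.

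For nonnegative real weights, the shortest path trade-off of Hair et al. [HLLZ26] gives, up to $n^{o(1)}$ factors, the LWS row of Table 1.

## 3 Ladder Computation Structure

Fix a constant $q\ge1$. A **$q$-rail problem** has $q$ disjoint finite partially ordered sets $U_1,\dots,U_q$. Their elements are *sites*, and $U$ is the set of all sites. Rail $j$ also has two *terminals*, $\bot_j$ below and $\top_j$ above all its sites. The input gives a weight to:

- each *rail pair*, a pair $u<u'$ in $U_j\cup\{\bot_j,\top_j\}$;
- each *rung pair*, a pair in $U_j\times U_{j+1}$.

A **ladder** $x$ of length $d\ge0$ picks a chain $x_{j,1}<\dots<x_{j,d}$ from each $U_j$. Its *edges* are the consecutive pairs of each sequence $\bot_j,x_{j,1},\dots,x_{j,d},\top_j$, together with the rungs $(x_{j,t},x_{j+1,t})$. The $q$ sites with index $t$ form *stage* $t$. The problem is to find the least total weight of a ladder. For $q=1$ this is a shortest path problem.

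We use two kinds of instances. The **planted instance** of a ladder $x$, also written $x$, has weight 0 on the edges of $x$ and weight 1 elsewhere.

For a **colored instance**, give each site a *port* toward its predecessor, one toward its successor, and one toward each neighboring rail. A *color* assigns bits to the ports of a site so that their sum is even. There are at most 8 colors per site. Each terminal has a single port, whose bit is 1 for $\top_1$ and 0 otherwise. Given a coloring $y$ of all sites, the weight of a pair is the XOR of the two ports that face each other. A *random* coloring picks the colors uniformly and independently.

For an edge $e$ of a ladder $x$, let $Z_e$ be the set of colorings of the sites of $x$ under which $e$ has weight 1 and all other edges of $x$ have weight 0.

**Lemma 1.** *A colored instance has no ladder of weight 0. If two edges $e,e'$ of a ladder meet at a site $u$, then every $z\in Z_e$ can be turned into a member of $Z_{e'}$ by recoloring only $u$. If $d\ge1$, every $Z_e$ is nonempty.*

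*Proof.* Modulo 2, the weight of a ladder is the sum of all ports of its sites and terminals, which is 1. For the second claim, flip the two ports of $u$ that belong to $e$ and $e'$. For the third, the all-zero coloring lies in $Z_e$ for the edge $e$ at $\top_1$. Any other edge is reached from $e$ by repeating the second claim. ∎

A circuit **separates** a random ladder $x$ if it accepts the planted instance with probability at least $1/3$ and rejects a random colored instance with probability at least $1/3$.

Suppose a randomized circuit is correct on all these instances. Then the two probabilities have expected sum at least $4/3$, so some circuit in its support separates $x$. It therefore suffices to bound separating circuits.

A random ladder is **$p$-spread** if, for every $j$, any $j$ distinct sites all lie on it with probability at most $p^j$.

## 4 Lower Bounds

We make the following assumptions throughout this section.

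- The numbers $q$ and $\gamma\in(0,1]$ are constants, and $k=\lceil 7/\gamma\rceil$. Hidden constants may depend on them.
- The parameter $n$ is large, and $|U|\le n^2$.
- The random ladder $x$ has length $d\ge1$ and is $p$-spread with $p=O(n^{-\gamma})$.
- The circuit separates $x$ and has $W\le n^6$ nodes. The size restriction loses nothing, since every bound we apply is $O(n^6)$.

We write $o$ for the output node, and $g(x)$ or $g(y)$ for the value of node $g$ on an instance.

### 4.1 Localizing the Gates

A *pattern* is a coloring of at most $k$ sites. We first replace each node by a function on patterns that looks at few sites.

**Lemma 2.** *Every node $g$ has a set $V_g$ of $O(\log^k n)$ sites and a function $\tau_g$ from patterns to $\mathbb R\cup\{\infty\}$ such that:*

*(a) $\tau_g(\rho)=\tau_g(\rho|_{V_g})$ for every pattern $\rho$.*

*(b) If $g$ is an input, then $V_g$ is the set of sites in its pair (empty for a constant), and $\tau_g(\rho)$ is the largest value of $g$ over the colorings that extend $\rho$.*

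*(c) If $g=g_1\circ g_2$, then $\tau_g(\rho)\le\tau_{g_1}(\rho)\circ\tau_{g_2}(\rho)$ for every $\rho$.*

*(d) $\tau_o(\emptyset)>0$.*

*Proof.* Let $P\le(8|U|+1)^k$ be the number of patterns, and let $\nu=\lceil 8^k\ln(4WP)\rceil=O(\log n)$. A *sunflower with core $\rho$* is a set of $\nu$ patterns that properly extend $\rho$, no two of which share a site outside $\rho$.

Define the inputs by (b), and process the gates in topological order. For $g=g_1\circ g_2$, define $\sigma_g$ by downward induction on the size of $\rho$, and then define $\tau_g$:
$$
\sigma_g(\rho)=\min\Big\{\tau_{g_1}(\rho)\circ\tau_{g_2}(\rho),\ \min_{\{\rho_1,\dots,\rho_\nu\}}\max_i\sigma_g(\rho_i)\Big\},
\qquad
\tau_g(\rho)=\min_{\rho'\subseteq\rho}\sigma_g(\rho').
$$
The inner minimum ranges over sunflowers with core $\rho$, and is $\infty$ if there are none. Property (c) is immediate.

Call $\rho$ *critical* if $\sigma_g(\rho)<\sigma_g(\rho')$ for every proper subpattern $\rho'$. Let $V_g$ be the union of the domains of the critical patterns. The minimum that defines $\tau_g(\rho)$ is attained at a critical subpattern, which gives (a).

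No sunflower consists of critical patterns, because the member with the largest $\sigma_g$ has a value at least that of the core. The Erdős–Rado lemma [ER60] states that more than $j!(s-1)^j$ sets of size $j$ always include $s$ sets whose pairwise intersections are all equal.

Suppose more than $j!(8^k\nu)^j$ domains of size $j\ge1$ carry critical patterns. Apply the lemma with $s=8^k\nu$, and pick a critical pattern on each of the $s$ domains. Some $\nu$ of them agree on the common intersection. These form a sunflower, a contradiction. Hence $|V_g|=O(\nu^k)$.

For (d), fix a sunflower attaining the inner minimum for each pair $(g,\rho)$ that has one. Call a coloring *exceptional* if, for some such pair, it extends $\rho$ but no member of the fixed sunflower. Given that a random coloring extends $\rho$, it extends the members independently, each with probability at least $8^{-k}$. So it is exceptional with probability at most $WP(1-8^{-k})^\nu\le1/4$.

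If $y$ is not exceptional, then $g(y)\le\tau_g(\rho)$ for every node $g$ and every pattern $\rho\subseteq y$. This holds for inputs by (b). For a gate, we check $g(y)\le\sigma_g(\rho)$ by the same induction that defines $\sigma_g$. The first term in the minimum is at least $g(y)$ by monotonicity. The second is at least $g(y)$ because $y$ extends a member of the fixed sunflower.

The circuit rejects with probability at least $1/3>1/4$, so it rejects some $y$ that is not exceptional. Thus $\tau_o(\emptyset)\ge o(y)>0$. ∎

The **bag** of a gate $g=g_1\circ g_2$ is $V_g\cup V_{g_1}\cup V_{g_2}$, and the bag of an input is $V_g$. The bags do not depend on $x$, and each has at most $\Lambda=O(\log^k n)$ sites. The **trace** $T_g$ is the set of sites of $x$ in the bag of $g$.

Call $x$ **regular** if the circuit accepts it, every trace has at most $k$ sites, and no site of $x$ is in $V_o$. The last two conditions fail with probability at most $W(\Lambda p)^{k+1}+\Lambda p=o(1)$. So $x$ is regular with probability at least $1/4$.

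**Lemma 3.** *If $x$ is regular, then every node $g$ has a set $E_g$ of edges of $x$ with the following properties. Say that $g$ **splits** a site if some but not all of its edges are in $E_g$.*

*(E1) $|E_g|\le1$ for every input $g$, and $E_o$ contains all edges.*

*(E2) $E_g\subseteq E_{g_1}\cup E_{g_2}$ for every gate $g=g_1\circ g_2$.*

*(E3) Every site split by $g$ or by a child of $g$ is in $T_g$.*

*Proof.* For a coloring $z$ of the sites of $x$, let $\hat g(z)=\tau_g(z|_{V_g})$. Define
$$E_g=\{e:\ \hat g(z)>g(x)\text{ for some }z\in Z_e\}.$$

Consider an input $g$. If it is a constant or has weight 1 in the planted instance, then $E_g$ is empty. Otherwise it is an edge $e$ of $x$. Then $\hat g(z)$ is the weight of $e$ under $z$, so $E_g=\{e\}$. For the output, $\hat o(z)=\tau_o(\emptyset)>0\ge o(x)$ for all $z$, and every $Z_e$ is nonempty. This proves (E1).

For a gate $g$, the restriction $z|_{T_g}$ is a pattern. Parts (a) and (c) of Lemma 2, applied to it, give $\hat g(z)\le\hat g_1(z)\circ\hat g_2(z)$. If $\hat g_1(z)\le g_1(x)$ and $\hat g_2(z)\le g_2(x)$, monotonicity yields $\hat g(z)\le g(x)$. This proves (E2).

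Finally, let $e,e'$ meet at a site $u\notin V_g$, and let $z\in Z_e$ witness $e\in E_g$. Recoloring $u$ as in Lemma 1 does not change $\hat g(z)$, so $e'\in E_g$. Hence a node splits only sites of its own set $V_g$, which proves (E3). ∎

### 4.2 Shallow Circuits Need Many Joins

Fix a regular $x$. A stage is *full* for $g$ if all edges at its sites are in $E_g$, *empty* if none is, and *mixed* otherwise. Let $N_g$ be the set of nonempty stages. A *run* of $g$ is a maximal interval of $N_g$.

A **front** is a set of $q$ sites of $x$, one on each rail, whose stages differ by less than $k$. Its *position* is the stage of its site on rail 1.

We use four facts.

- **(F1)** A mixed stage contains a split site, since its sites are connected by rungs. So each node has at most $k$ mixed stages.
- **(F2)** Strictly between a full stage and an empty stage, every rail has a split site. Indeed, the rail starts inside $E_g$ and ends outside it. In particular, such stages are never adjacent.
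- **(F3)** Let $R$ be a run of $g$ with $|R|>k$ that contains neither stage 1 nor stage $d$. Its two end stages are mixed, by (F2). Its first $k$ stages contain a front of sites split by $g$, and so do its last $k$ stages. To see this, note that one of the first $k+1$ stages is full by (F1), and apply (F2).
- **(F4)** If $g$ is a gate and an interval $I\subseteq N_g$ contains no site of $T_g$, then $I$ lies in a run of a child. By (E3), (F1) and (F2), each child is full throughout $I$ or empty throughout $I$. By (E2), they are not both empty.

Three disjoint fronts at positions $t_1<t_2<t_3$ form a **long triple** if $\max\{t_2-t_1,\,t_3-t_2\}\ge2D$. The *value* of the triple is $\min\{t_2-t_1,\,t_3-t_2,\,D\}$.

**Lemma 4.** *Suppose the circuit has depth at most $D$, where $D\ge k$. Let $K\in\{k,D\}$ and $d=64k(k+1)DK$, and let $x$ be regular.*

*(a) At least $2D$ gates have a trace containing two disjoint fronts and one further site.*

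*(b) If $K=D$, there are distinct gates, each with a long triple in its trace, such that the values of these triples sum to at least $2D^2$.*

*Proof.* Divide the stages into $4(k+1)D$ *windows* of length $L=16kK$. For a window $J$, let $h(J)$ be the least depth of a node $g$ with $J\subseteq N_g$. By (E1), an input has at most two nonempty stages, and $1\le h(J)\le D$.

*Few windows are reached from the ends.* Call $J$ *left-open* if some node of depth at most $h(J)$ has a run that contains stage 1 and meets $J$.

Among the left-open windows with a given value $h$ of $h(J)$, take the last one, and let $g$ be its witness. Every earlier window lies in $N_g$. By (F4), each of them either contains a site of $T_g$ or has a smaller value than $h$. So at most $k+1$ left-open windows have value $h$, and at most $(k+1)D$ windows are left-open in all.

Define *right-open* symmetrically. At least $2(k+1)D$ windows are neither, and we call them *closed*.

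*Descending from a closed window.* Let $J$ be closed. Put $I_0=J$, and take $g_0$ of depth $h(J)$ with $J\subseteq N_{g_0}$. Given $I_i\subseteq N_{g_i}$ with $|I_i|\ge L/2$, the node $g_i$ is a gate, and we define:

- $R_i'$, the run of $g_i$ that contains $I_i$;
- $R_i$, a run of a child of $g_i$ that has the largest intersection with $I_i$;
- $g_{i+1}$, that child, and $I_{i+1}=R_i\cap I_i$;
- the *loss* $\lambda_i=|I_i|-|I_{i+1}|$.

We stop when $|I_i|<L/2$. There are at most $D$ steps, their gates are distinct, and their total loss exceeds $L/2$. Since $J$ is closed, no $R_i$ or $R'_i$ contains stage 1 or stage $d$.

Removing the stages that meet $T_{g_i}$ cuts $I_i$ into at most $k+1$ intervals. By (F4),
$$|R_i|\ \ge\ \frac{L/2-k}{k+1}\ \ge\ \frac{L}{4k}=4K .$$
By (F3) and (E3), the trace $T_{g_i}$ therefore contains two disjoint fronts, one at each end of $R_i$. Their positions differ by at least $4K-2k\ge2K$.

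If $\lambda_i>0$, then $T_{g_i}$ has a site in $J$, again by (F4). So each gate has positive loss for at most $k$ windows.

*Part (a).* The minimality of $h(J)$ gives $\lambda_0>0$. Hence one end stage of $R'_0$ lies outside $R_0$. That stage is mixed for $g_0$, and supplies the further site. This gives at least $2(k+1)D/k\ge2D$ distinct gates.

*Part (b).* Suppose $\lambda_i\ge4k$. On one side, $R'_i$ extends beyond $R_i$ by at least $\lambda_i/2$ stages. The front at that end of $R'_i$ lies outside $R_i$. Its position is at distance at least $\lambda_i/2-k\ge\lambda_i/4$ from the nearer front of $R_i$. So $T_{g_i}$ contains a long triple of value at least $\min\{\lambda_i/4,D\}$.

The steps with $\lambda_i<4k$ lose at most $4kD$ in total, and $L/2=8kD$. The other steps thus lose at least $4kD$, and their values sum to at least $D$. Now sum over the closed windows, keeping only the best triple of each gate. The total is at least $2(k+1)D\cdot D/k\ge2D^2$. ∎

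From now on we assume $D\ge k$, since raising $D$ to $k$ changes only constant factors.

**Corollary 5.** *With $d$ as in Lemma 4, we have $W=\tilde\Omega(D/p^{2q+1})$. If $K=D$, then also $W=\tilde\Omega(D/p^{3q})$.*

*Proof.* A given trace has at least $j$ sites with probability at most $(\Lambda p)^j$. With probability at least $1/4$, Lemma 4(a) gives $2D$ traces with at least $2q+1$ sites. Each value is at most $D$, so Lemma 4(b) gives $2D$ traces with at least $3q$ sites. Compare expectations. ∎

We apply the corollary to the *block ladder*. Each rail has $d$ consecutive blocks of $\ell$ sites, and $x_{j,t}$ is chosen independently and uniformly from block $t$ of rail $j$. This ladder is $(1/\ell)$-spread.

### 4.3 Two-Dimensional Tables

In a two-dimensional table, the block ladder stays near the diagonal, and a circuit could ignore the rest of the table. To get the right powers of $D$, we also randomize the offset and the direction.

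Let $\ell=\lfloor m/(3d)\rfloor$, and form $3d$ consecutive blocks of $\ell$ integers in $\{1,\dots,m\}$. Choose a continuous function $\psi$ on $[0,d]$ as follows. The value $\psi(0)$ is uniform in $[0,d]$. On each *segment* $[iK,(i+1)K]$, the function is linear with an independent slope that is uniform in $[1,2]$.

For $t=1,\dots,d$, independently pick a uniform *row* $a_t$ from block $t$ and a uniform *column* $b_t$ from block $\lceil\psi(t)\rceil$. Both sequences are strictly increasing. We call this the **drifting ladder**. A row $a$ and a column $b$ are *aligned* if $a=a_t$ and $b=b_{t'}$ for some $t,t'$ with $|t-t'|<k$.

**Lemma 6.** *Fix $j$ distinct rows and columns.*

*(a) They are all picked with probability at most $\ell^{-j}$.*

*(b) The probability that they are all picked and a specified pair among them is aligned is $O(\ell^{-j}/d)$.*

*(c) Let $K=D$ and $j=6$, and group the indices into three row–column pairs. Suppose the rows lie in blocks $t_1<t_2<t_3$ with $\max\{t_2-t_1,t_3-t_2\}\ge2D$. Put $v=\min\{t_2-t_1,t_3-t_2,D\}$. The probability that all three pairs are aligned is $O(\ell^{-6}/(dDv))$.*

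*Proof.* Part (a) holds even conditioned on $\psi$. If a row in block $t$ is aligned with a column in block $u$, then $|\psi(t)-u|\le2k$. This event depends only on $\psi$. Given all slopes, it has probability at most $4k/d$ over the choice of $\psi(0)$. This proves (b).

For (c), alignment confines $\psi(t_1)$ to a fixed interval of length $4k$. It confines each of $\psi(t_2)-\psi(t_1)$ and $\psi(t_3)-\psi(t_2)$ to a fixed interval of length $8k$.

Assume $t_2-t_1\ge2D$; the other case is symmetric. Some segment $S$ lies inside $[t_1,t_2]$. Some other segment overlaps $[t_2,t_3]$ in length at least $v/2$. We reveal $\psi$ in three steps.

1. Reveal all slopes except that of $S$. This determines $\psi(t_3)-\psi(t_2)$, which lands in its interval with probability at most $16k/v$.
2. Reveal the slope of $S$. Then $\psi(t_2)-\psi(t_1)$ lands in its interval with conditional probability at most $8k/D$.
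3. Reveal $\psi(0)$. Then $\psi(t_1)$ lands in its interval with conditional probability at most $4k/d$.

Multiplying these bounds by $\ell^{-6}$ proves (c). ∎

**Theorem 7.** *Consider the 2-rail problem in which each rail is a copy of $\{1,\dots,m\}$. Every randomized monotone circuit of depth $D$ for its zero test has*
$$W=\tilde\Omega\big(m^3+m^5/D^3+m^6/D^7\big).$$

*Proof.* Take $n=m$ and $\gamma=1/3$. The three terms dominate for $D\ge m^{2/3}$, for $m^{1/4}\le D\le m^{2/3}$, and for $D\le m^{1/4}$, respectively.

*The first term.* This case is an analogue of the classical bound for triangle detection [Raz85, AB87]. Use the block ladder with $d=2$ and $\ell=\lfloor m/2\rfloor$. Its four sites form a 4-cycle.

For regular $x$, take a node $g$ of least depth such that $E_g$ contains two edges of this cycle. By (E1) and (E2), it is a gate, each child has exactly one cycle edge, and the two edges differ. Each child splits both ends of its edge, so $|T_g|\ge3$. Hence $W(\Lambda/\ell)^3\ge1/4$.

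*The second term.* Let $D\le m^{2/3}$, and use the drifting ladder with $K=k$. Then $d=\Theta(D)$ and $\ell=\Theta(m/D)=\Omega(m^{1/3})$.

A front is an aligned pair. By Lemma 6(b), a given trace contains two disjoint fronts and a further site with probability $O(\Lambda^5\ell^{-5}/d)$. By Lemma 4(a), the expected number of such gates is at least $D/2$. So $W=\tilde\Omega(Dd\ell^5)=\tilde\Omega(m^5/D^3)$.

*The third term.* Let $D\le m^{1/4}$, and use the drifting ladder with $K=D$. Then $d=\Theta(D^2)$ and $\ell=\Theta(m/D^2)=\Omega(m^{1/2})$.

Three row–column pairs in a bag determine their value $v$ through the blocks of their rows. By Lemma 6(c), their expected contribution as a long triple is $O(\ell^{-6}/(dD))$. A bag has at most $\Lambda^6$ such choices. By Lemma 4(b), the expected sum over all gates is at least $D^2/2$. So $W=\tilde\Omega(D^2\cdot dD\,\ell^6)=\tilde\Omega(m^6/D^7)$. ∎

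## 5 A Matching Upper Bound

Consider a DAG of size polynomial in $n$, with real weights and a source. Suppose its vertices are partitioned into *blocks*, and the blocks are arranged in $O(D)$ *waves*. Every edge between different blocks must lead to a later wave.

A *$\beta$-hopset* of a block is a set of weighted edges on its vertices with two properties. Each finite weight is the length of a path inside the block between the same endpoints. Each distance inside the block is attained by at most $\beta$ of these edges. We keep one edge per pair, so a block with $b$ vertices has at most $b^2$ hopset edges.

> **Algorithm 1.**
> 1. Compute a $\beta$-hopset of every block, in parallel.
> 2. For each wave in order, and for all its blocks in parallel:
>    - Set $F(v)$ to the minimum of $F(u)+w(u,v)$ over the edges $(u,v)$ from earlier waves. Use 0 for the source and $\infty$ for an empty minimum.
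>    - Run $\beta$ rounds of Bellman–Ford on the hopset.

**Lemma 8.** *Algorithm 1 computes all distances from the source. Step 2 has span $O(D\beta\log n)$. Its work is linear in the size of the DAG plus $\beta$ times the total size of the hopsets.*

*Proof.* A path that leaves a block cannot return to it. So a shortest path to $v$ ends with a shortest path inside the block of $v$. That part starts at the source or follows an edge from an earlier wave. Correctness follows by induction on the waves. Each round is a parallel loop of minimum reductions, with span $O(\log n)$. ∎

**Lemma 9.** *Let a block have $b$ vertices and $\mu$ edges.*

*(a) A 1-hopset can be computed with $O(b^3\log b)$ work and $O(\log^2 b)$ span.*

*(b) If the block has $h$ given levels, with every edge leading to a later level, a 1-hopset can be computed with $O(b(b+\mu))$ work and $O(h\log b)$ span.*

*(c) With high probability, an $O(\log n)$-hopset can be computed with $\tilde O(b(b+\mu)+(b/D)^3)$ work and $\tilde O(D)$ span.*

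*Proof.* For (a), use repeated $(\min,+)$ squaring. For (b), sweep the levels from every source in parallel.

For (c), let $J=\lceil\log_2D\rceil$. Let $H_0$ contain all vertices. For $1\le i\le J$, let $H_i$ consist of $\lceil b/2^i\rceil$ independent uniform samples. Put $h_i=\lceil c_0 2^i\ln n\rceil$ for a large constant $c_0$.

From each $u\in H_i$, run $\min\{h_i,b\}$ rounds of Bellman–Ford. Add an edge from $u$ to every vertex, with the computed weight. This takes $O(b(b+\mu)\log n)$ work for each $i$. Then close the edges among $H_J$ by repeated squaring. The total work and span are as stated.

Fix one shortest path for each pair of vertices. A given set of $h_i$ vertices misses $H_{\min\{i+1,J\}}$ with probability at most $n^{-c_0/2}$. So with high probability, for all $i\le J$, every $h_i$ consecutive vertices of every fixed path include a vertex of $H_{\min\{i+1,J\}}$.

Follow such a path from its first vertex, which is in $H_0$. From a vertex of $H_i$ with $i<J$, one hopset edge reaches either the end of the path or a later vertex in $H_{i+1}$. Consecutive vertices of $H_J$ on the path are at most $h_J$ edges apart. So one closure edge reaches the last of them, and one more edge reaches the end. This uses at most $J+2$ edges and has the length of the path. ∎

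The sampling does not depend on the weights, so these are monotone algorithms.

## 6 Dynamic Programming Recurrences

We take the four recurrences from [BG18], writing $F$ for the table. The weights are the inputs, and the output is the last table entry. All lower bounds in this section use $\gamma=1/3$.

One observation gives the sequential terms for LWS and RNA. Suppose a yes-instance and a no-instance differ in a single weight. Then a correct randomized circuit contains that weight as an input with probability at least $1/3$. So $W$ is at least a third of the number of such weights.

### 6.1 LWS Recurrence

With $F_0=0$, the recurrence is
$$F_j=\min_{0\le i<j}\{F_i+w(i,j)\}.$$
Computing $F_n$ is the 1-rail problem on the sites $1,\dots,n-1$.

Every weight lies on some path from 0 to $n$, so the observation above gives $\Omega(n^2)$. For $D\le\sqrt n$, use the block ladder with $K=k$, so that $d=\Theta(D)$ and $\ell=\Theta(n/D)$. Corollary 5 gives $W=\tilde\Omega(D\ell^3)=\tilde\Omega(n^3/D^2)$.

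For the upper bound, use $D$ blocks of $O(n/D)$ consecutive entries and Lemma 9(a). This is essentially the algorithm of [GP94].

**Theorem 10.** *The LWS recurrence has trade-off $n^2+n^3/D^2$. The algorithm is deterministic.*

### 6.2 GAP Recurrence

With $F_{0,0}=0$, and omitting terms with negative indices, the recurrence is
$$F_{i,j}=\min\Big\{\min_{i'<i}\{F_{i',j}+w(i',i)\},\ \min_{j'<j}\{F_{i,j'}+w'(j',j)\},\ F_{i-1,j-1}+r(i,j)\Big\}.$$

**Lower bound.** We embed the problem of Theorem 7. Let $n=2m+1$; for even $n$, append one free diagonal step. Number the terminals of each rail 0 and $m+1$, and set:

- $w(2a,2a'-1)$ to the weight of the pair $(a,a')$ on rail 1;
- $w'(2b,2b'-1)$ to the weight of the pair $(b,b')$ on rail 2;
- $r(2a,2b)$ to the weight of the rung $(a,b)$;
- all other weights to 1.

From a cell with two even coordinates, a path of weight 0 must take one gap in each coordinate, in either order. It then has two odd coordinates. Unless it has reached $(n,n)$, it must take a diagonal step, which makes both coordinates even again. So $F_{n,n}=0$ exactly when some ladder has weight 0, and Theorem 7 applies.

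**Upper bound.** A *grid DAG* has the cells of the table as vertices. Its edges go forward along a row, forward along a column, or one step diagonally, and have arbitrary weights. GAP is a special case.

Cut the table into at most $D^2$ square blocks of side $s=O(n/D)$. The anti-diagonals of blocks are the waves. A block has $O(s^2)$ vertices, $O(s^3)$ edges and $O(s)$ levels. Lemmas 8 and 9(c) give span $\tilde O(D)$ and work
$$\tilde O\big(n^3+D^2(s^5+s^6/D^3)\big)=\tilde O\big(n^3+n^5/D^3+n^6/D^7\big).$$

For $D\ge\sqrt n$ we have $s=O(D)$, and can use Lemma 9(b) instead. The algorithm is then deterministic, with $O(n^3+n^5/D^3)$ work and $O(D\log n)$ span. Taking $D=\lceil n^{2/3}\rceil$ gives $O(n^3)$ work.

For $D<\sqrt n$ there is also a deterministic way to get a 1-hopset of a block. Cut it into at most $D^2$ sub-blocks of side $O(s/D)$, and close these by Lemma 9(a). Then run Step 2 of Algorithm 1 inside the block from every source. This costs $\tilde O(s^5+s^6/D^2)$ per block, and $\tilde O(n^5/D^3+n^6/D^6)$ in total. It matches the lower bound when $D\ge n^{1/3}$.

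**Theorem 11.** *The GAP recurrence has trade-off $n^3+n^5/D^3+n^6/D^7$. The algorithm is deterministic for $D\ge n^{1/3}$. In particular, GAP can be solved deterministically with $O(n^3)$ work and $O(n^{2/3}\log n)$ span.*

### 6.3 RNA Recurrence

Given the entries of row 0 and column 0, the recurrence for $i,j>0$ is
$$F_{i,j}=\min_{i'<i,\ j'<j}\{F_{i',j'}+w(i',j',i,j)\}.$$
Set $F_{0,0}=0$ and the other boundary entries to 1. The zero test is then that of the 1-rail problem on the cells $\{1,\dots,n-1\}^2$, ordered by strict increase in both coordinates. The number of relevant weights gives $\Omega(n^4)$.

For $D\le\sqrt n$, take the drifting ladder with $m=n-1$ and $K=k$, and let the site at stage $t$ be the cell $(a_t,b_t)$. Here $d=\Theta(D)$ and $\ell=\Theta(n/D)$, and the ladder is $\ell^{-2}$-spread.

Three cells on the ladder have six distinct indices, among them an aligned pair. By Lemma 6(b), a given trace has three sites with probability $O(\Lambda^3\ell^{-6}/d)$. Lemma 4(a) then gives $W=\tilde\Omega(Dd\ell^6)=\tilde\Omega(n^6/D^4)$.

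For the upper bound, join a new source to the boundary cells, with the given entries as weights. Use the blocks of Section 6.2 with Lemma 9(a). The work is $\tilde O(n^4+D^2(n/D)^6)$.

**Theorem 12.** *The RNA recurrence has trade-off $n^4+n^6/D^4$. The algorithm is deterministic.*

### 6.4 Parenthesis Recurrence

With $F_{i,i+1}=0$, the recurrence is
$$F_{i,j}=\min_{i<l<j}\{F_{i,l}+F_{l,j}+w(i,l,j)\},$$
and the output is $F_{0,n}$.

Let $c=\lfloor(n-1)/2\rfloor$. Every interval lies in one of the halves $[0,c]$ and $[c+1,n]$, or has the form $[c-i,\,c+1+j]$ with $i,j\ge0$. Identify the latter with the cell $(i,j)$.

Splitting such an interval leaves one part inside a half. The other part is a cell $(i',j)$ with $i'<i$, or a cell $(i,j')$ with $j'<j$. So once the halves are solved, the remaining entries are the distances from $(0,0)$ in a grid DAG without diagonal edges. The weight of an edge is its own input $w(\cdot,\cdot,\cdot)$ plus one entry from a half.

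**Lower bound.** Give weight 0 to all splits of intervals inside a half. We may then choose the edge weights of the grid freely. Take the largest $m$ with $2m+1\le c$. For rail pairs $(a,a')$ and $(b,b')$, use the edges
$$(2a,2b)\to(2a'-1,2b)\to(2a'-1,2b'-1)\to(2a',2b'-1)\to(2a',2b').$$
Their weights are, in order, those of $(a,a')$, of $(b,b')$, of the rung $(a',b')$, and 0. The last two edges are used only when $a',b'\le m$. Join $(2m+1,2m+1)$ to the last cell by a free path, and give all other edges weight 1.

The parities of a cell determine which of the four edge types can follow it. So paths of weight 0 correspond to ladders of weight 0, and Theorem 7 applies.

**Upper bound.** Solve the halves recursively in parallel, and then run the grid algorithm of Section 6.2. Use the same $D$ at all levels, capped at the size of the subproblem. The work of a level decreases geometrically, and there are $O(\log n)$ levels. If we instead use $D=\lceil n'^{2/3}\rceil$ on a subproblem of size $n'$, the spans decrease geometrically too.

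**Theorem 13.** *The Parenthesis recurrence has trade-off $n^3+n^5/D^3+n^6/D^7$. The algorithm is deterministic for $D\ge n^{1/3}$. In particular, Parenthesis can be solved deterministically with $O(n^3)$ work and $O(n^{2/3}\log n)$ span.*

## 7 Reachability and Shortest Paths in Sparse DAGs

Fix a DAG $G$ with a source and a sink. The *reachability problem of $G$* asks whether the source reaches the sink in a given subgraph of $G$. It is the zero test for the distance between them. If $G$ has $N$ edges, a topological sweep solves it with $O(N)$ monotone gates.

**Theorem 14.** *Fix $0<\varepsilon\le1/2$. For all $1\le D\le N$, there is a DAG with $O(N)$ edges such that every randomized monotone circuit of depth $D$ for its reachability problem has size*
$$\Omega\big(N^{-\varepsilon}(N^2/D+N^3/D^5)\big).$$
*Conversely, for every fixed DAG with $N$ edges, single-source distances can be computed by a randomized $(\min,+)$ circuit of size $\tilde O(N^2/D+N^3/D^5)$ and depth $\tilde O(D)$.*

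*Proof.* For the upper bound, discard isolated vertices and cut a topological order into $D$ blocks of $b=O(N/D)$ vertices. Lemmas 8 and 9(c) give size $\tilde O(Nb+Db^2+b^3/D^2)$, as claimed.

For the lower bound, a single path suffices when $D>N^{1-\varepsilon}$, so assume $D\le N^{1-\varepsilon}$. Choose $q$ with $q+1\ge4/\varepsilon$, and put $n=N$ and $\gamma=\varepsilon/(q+1)$. Let $K=D$ if $D\le N^{1/4}$, and $K=k$ otherwise. Take $d$ from Lemma 4, and let
$$\ell=\lfloor(N/d)^{1/(q+1)}\rfloor=\Omega(N^\gamma).$$
Consider the block ladder with $q$ rails, each with $d$ blocks of $\ell$ sites.

We build a layered DAG whose paths spell out the possible block ladders. A vertex records its layer and one current site or terminal for each rail. The source is $(\bot_1,\dots,\bot_q)$. For each stage $t$ there are $2q-1$ layers of edges.

- In the first $q$ layers, the coordinates are replaced one at a time by sites of block $t$. Each such edge carries the weight of its rail pair.
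- In the next $q-1$ layers, the tuple stays fixed. These edges carry the weights of its $q-1$ rungs.

Finally, $q$ more layers replace the coordinates by $\top_1,\dots,\top_q$ in the same way. The DAG has $O(d\ell^{q+1})=O(N)$ edges.

Every source-to-sink path has the weight of a ladder, and every block ladder gives such a path. So a circuit for this DAG is correct on all planted and colored instances, and Corollary 5 applies with $p=1/\ell$.

If $K=k$, then $d=\Theta(D)$, and
$$W=\tilde\Omega(D\ell^{2q+1})=\tilde\Omega\big(N^{2-1/(q+1)}/D\big).$$
If $K=D$, then $d=\Theta(D^2)$, and
$$W=\tilde\Omega(D\ell^{3q})=\tilde\Omega\big(N^{3-3/(q+1)}/D^5\big).$$
In each case we have bounded the larger of the two terms in the statement. Since $3/(q+1)<\varepsilon$, the theorem follows. ∎

The depth reduction of Valiant, Skyum, Berkowitz and Rackoff [VSBR83] cubes the size of a circuit, up to factors polynomial in its degree. For monotone circuits, Theorem 14 shows that the exponent 3 is necessary. Take $D=N^\delta$ for a small $\delta>0$. The path polynomial of the DAG above has a monotone circuit of size $O(N)$ and degree $O(N^{2\delta})$. Any monotone arithmetic circuit for it yields a Boolean one for reachability, so depth $N^\delta$ requires size $\Omega(N^{3-\varepsilon-5\delta})$.

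## 8 Conclusions and Future Work

For monotone algorithms, the extra work in low-span DP is necessary, and Table 1 gives its amount. All the lower bounds come from one fact: a shallow circuit has to join many interior pieces of a solution. Several questions remain.

1. For GAP and Parenthesis with $D<n^{1/3}$, the best deterministic work lies between $n^6/D^7$ and $n^6/D^6$. Does randomness help in this range?
2. We have not optimized cache complexity. Can span $\tilde O(n^{2/3})$ be combined with the cache-oblivious and write-efficient bounds of [BG18] for every cache size?
3. Our polylogarithmic losses are large. Can they be removed for $(\min,+)$ circuits?
4. For arbitrary real weights, can a non-monotone algorithm solve Parenthesis with $\tilde O(n^3)$ work and span polynomially below $n^{2/3}$?
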